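\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmr}{\mathrm{r}}
\newcommand{\rma}{\mathrm{a}}
\newcommand{\rmc}{\mathrm{c}}
\newcommand{\rms}{\mathrm{s}}
\newcommand{\rmw}{\mathrm{w}}
\newcommand{\rmin}{\mathrm{in}}
\newcommand{\rmout}{\mathrm{out}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
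\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sL}{\mathscr{L}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The viscous structure of regular shock reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the reflection of a weak oblique shock from an adiabatic slip wall in the steady
two-dimensional Navier--Stokes--Fourier equations. For every supersonic Mach number we construct
an exact solution in the whole half plane that connects the incident shock layer to the reflected
one. Among small solutions it is determined by its upstream behavior, so that the reflection
selects the position of the outgoing layer and a wake along the wall. We compute the enthalpy
flux of this wake to leading order. The equations are not an evolution problem in the direction
of the flow, their linearization has no spectral gap, and the wake emits slowly decaying sound.
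We deal with these obstacles through a weighted estimate on the entire plane and a farfield-core
decomposition that includes the emitted sound and its scattering by the reflected shock.
\end{abstract}

\section{Introduction}\label{s:1}

This paper concerns steady flows of a viscous, heat-conducting ideal gas in the half plane $x_2>0$,
\begin{equation}\label{e:ns}
\dv(\rho\bu)=0,\qquad
\dv(\rho\bu\otimes\bu+pI-\mathbb S)=0,\qquad
\dv(\rho H\bu-\mathbb S\bu-\kappa\nabla\theta)=0.
\end{equation}
Here $\bu=(u,v)$ is the velocity, $\theta$ is the temperature, and
\[
p=R\rho\theta,\qquad H=\tfrac12|\bu|^2+c_p\theta,\qquad c_p=\frac{\gamma R}{\gamma-1},\qquad
\mathbb S=\mu(\nabla\bu+\nabla\bu^T)+\mu'(\dv\bu)I,
\]
with $R>0$, $\gamma>1$. The transport coefficients are smooth functions of $(\rho,\theta)$ with
$\mu,\kappa>0$ and $\mu+\mu'\geq0$. The wall is adiabatic and exerts no shear stress,
\begin{equation}\label{e:wall}
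v=\partial_{x_2}u=\partial_{x_2}\theta=0\qquad\text{on }x_2=0.
\end{equation}
Equivalently, $x_2=0$ is a line of symmetry, on which two shocks of equal strength may cross.
We describe the state of the gas by $U=(p,w,u,\theta)$, where $w=v/u$.

Fix a uniform flow $U_0=(p_0,0,u_0,\theta_0)$ with Mach number $M=u_0/\sqrt{\gamma R\theta_0}>1$.
For small $\eps>0$ the Euler equations have a piecewise constant solution near $U_0$, known as
\emph{regular reflection} \cite{CF}. An incident shock along $x_2=-t_\rmi x_1$, $x_1<0$, turns the
flow towards the wall and produces a state $U_1$ with $p_1=p_0+\eps$. A reflected shock along
$x_2=t_\rmr x_1$, $x_1>0$, turns it back and produces a state $U_2$ with $w_2=0$ and
$p_2=p_1+\eps+O(\eps^2)$. Both slopes equal $(M^2-1)^{-1/2}+O(\eps)$.

Each of the two shocks has a viscous structure. By a theorem of Gilbarg \cite{Gi}, \eqref{e:ns} has
planar solutions $\Sigma_\rmi(x_2+t_\rmi x_1)$ and $\Sigma_\rmr(x_2-t_\rmr x_1)$, unique up to
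translation, with
\[
\Sigma_\rmi(-\infty)=U_0,\qquad \Sigma_\rmi(+\infty)=\Sigma_\rmr(+\infty)=U_1,\qquad
\Sigma_\rmr(-\infty)=U_2 .
\]
We ask whether the reflection as a whole has one.

\begin{Definition}[Viscous regular reflection]\label{d:1}
A classical solution $U$ of \eqref{e:ns}--\eqref{e:wall} is a viscous regular reflection if
$U\to U_1$ as $x_2\to\infty$, locally uniformly in $x_1$, and if, for some constants $b_\rmi,b_\rmr$,
\begin{equation}\label{e:lim}
\lim_{x_1\to-\infty}\sup_{x_2\geq0}|U-\Sigma_\rmi(x_2+t_\rmi x_1-b_\rmi)|=0,\qquad
\lim_{x_1\to+\infty}\sup_{x_2\geq0}|U-\Sigma_\rmr(x_2-t_\rmr x_1-b_\rmr)|=0 .
\end{equation}
\end{Definition}

In the following statement, $d_u=\rho u\mu$ and $d_\theta=\rho u\kappa/c_p$ are evaluated at $U_2$.

\begin{Theorem}[Existence and wake selection]\label{t:1}
For every supersonic state $U_0$ there is $\eps_0>0$ such that a viscous regular reflection exists
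for all $0<\eps<\eps_0$. Along the wall it satisfies
\begin{equation}\label{e:wallwake}
u(x_1,0)-u_2-\frac{m_u}{\sqrt{4\pi d_ux_1}}\in L^2(1,\infty),\qquad
\theta(x_1,0)-\theta_2-\frac{m_\theta}{\sqrt{4\pi d_\theta x_1}}\in L^2(1,\infty).
\end{equation}
The constants $m_u,m_\theta$ are determined by the two planar layers. With $\mu,\kappa$ evaluated
at $U_0$,
\begin{equation}\label{e:flux}
u_2m_u+c_pm_\theta=-4\Big(2\mu-\frac{\kappa}{c_p}\Big)\frac{\sqrt{M^2-1}}{(\rho_0u_0)^2}\,\eps^2+O(\eps^3).
\end{equation}
\end{Theorem}

Since $x_1^{-1/2}\notin L^2(1,\infty)$, \eqref{e:wallwake} identifies $m_u$ and $m_\theta$. By
\eqref{e:flux}, the wake is present whenever the Prandtl number $\mu c_p/\kappa$ differs from $1/2$
and $\eps$ is small. Theorem \ref{t:2} below adds a uniform description of the flow and a uniqueness
statement.

The mathematical theory of shock reflection is largely inviscid; see \cite{CF}, and \cite{ChF} for
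global self-similar potential flows. The internal structure of reflections has been explored
numerically, for instance in \cite{BT,KB,SK}. To our knowledge, its existence has not been proved
for any nonzero shock strength. The closest rigorous results are in one space dimension. Serre
\cite{Se} introduced solutions defined for all times in order to describe wave interactions in
parabolic systems with artificial viscosity. Bressan, Caravenna, and Shen \cite{BCS} showed that
such solutions give the local limit of viscous approximations near the merger of two shocks of a
scalar law. For the one-dimensional isentropic Navier--Stokes equations, the inviscid limit through
a collision of weak shocks is established in \cite{HWWY,LWW}. Theorem \ref{t:1} provides an entire
interaction profile in two space dimensions, for the full system with its physical dissipation.

Three difficulties arise in the proof. First, the steady supersonic Euler equations are hyperbolic
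with $x_1$ as time, but \eqref{e:ns} is elliptic in $(\bu,\theta)$. There is no Cauchy problem to
solve, and we have to invert the linearization on the whole plane at once, in the absence of a
spectral gap. We work with flux potentials and weights along transverse characteristics, as in the
stability theory of Goodman \cite{Go} and Matsumura and Nishihara \cite{MN}. A Fourier estimate
makes derivatives small, and a Jacobian identity then removes the viscous coupling between
characteristic families. Second, conservation of mass, momentum, and energy obstructs solvability.
We use a farfield-core decomposition, in which free parameters of the farfield compensate for such
obstructions; see \cite{MS} for this technique. Here the parameters are a shift and the masses of
two diffusion waves, as in the one-dimensional theory \cite{Liu,SX,HM}. Third, the wake displaces
the surrounding gas and emits sound whose potential decays only like $x_1^{-1/2}$. This makes the
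basic energy norm diverge logarithmically. We compute the sound wave together with its scattering
by the reflected shock, and add both to the farfield.

\paragraph{Outline.} Section \ref{s:2} introduces stream coordinates and the farfield, and states
a linear solvability result and a refined version of Theorem \ref{t:1}. Section \ref{s:3} derives
the refined theorem from the linear one, which is proved in Section \ref{s:4}. Section \ref{s:5}
contains the computation of \eqref{e:flux} and a short discussion.

\section{Shock layers, farfield asymptotics, and refined statements}\label{s:2}

We rewrite the equations in Section \ref{s:21}, assemble the farfield in Section \ref{s:22}, and
state our results in Section \ref{s:23}. Throughout, $\eps$ is small. The constants $c,C>0$, and
those implicit in $\lesssim$ and $O(\cdot)$, are independent of $\eps$. We write $\|\cdot\|$ for
the norm in $L^2(\R^2)$ and $\langle y\rangle=(1+y^2)^{1/2}$.

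\subsection{Stream coordinates}\label{s:21}

Let $x=x_1$, let $y$ be the stream function, $\rmd y=\rho u\,\rmd x_2-\rho v\,\rmd x_1$, with $y=0$
on the wall, and set $\tau=1/(\rho u)$. Then $\partial_{x_1}=\partial_x-w\tau^{-1}\partial_y$,
$\partial_{x_2}=\tau^{-1}\partial_y$, and every vector field $(A_1,A_2)$ satisfies
\begin{equation}\label{e:piola}
\partial_x(\tau A_1)+\partial_y(A_2-wA_1)=\tau(\partial_{x_1}A_1+\partial_{x_2}A_2)+A_1(\tau_x-w_y).
\end{equation}
From now on $(\partial_1,\partial_2)=(\partial_x,\partial_y)$, the operators $\nabla$ and $\dv$ refer
to these variables, and we sum over a repeated index $j=1,2$. By \eqref{e:piola}, system
\eqref{e:ns} becomes
\begin{equation}\label{e:main}
\dv\cF(U)=0,\qquad \cF=(P,Q),\qquad P=F(U)-B^{1j}(U)\partial_jU,\qquad Q=G(U)-B^{2j}(U)\partial_jU,
\end{equation}
where
\[
F=(\tau,\ u+p\tau,\ v,\ H),\qquad G=(-w,\ -pw,\ p,\ 0).
\]
The viscous terms are $B^{1j}\partial_jU=\tau A_1$ and $B^{2j}\partial_jU=A_2-wA_1$, with
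$A_i=(0,\mathbb S_{1i},\mathbb S_{2i},(\mathbb S\bu)_i+\kappa\partial_{x_i}\theta)$. We will use that
\begin{equation}\label{e:struct}
\text{$G$ depends only on $(p,w)$,\quad $G_1$ is linear,\quad the first row and column of each $B^{ij}$ vanish.}
\end{equation}

\paragraph{Symmetry.} Let $\cR=\mathrm{diag}(1,-1,1,1)$ and $\cJ=\mathrm{diag}(1,1,-1,1)$. The
mirror images of a state $U$, a flux $g=(g^1,g^2)$, and a flux potential $W$ are
\[
\cR U(x,-y),\qquad (\cJ g^1,-\cJ g^2)(x,-y),\qquad -\cJ W(x,-y).
\]
An object equal to its mirror image is called symmetric. The maps $\cF$ and
$W\mapsto\nabla^\perp W=(-W_y,W_x)$ commute with mirroring. Symmetric solutions satisfy
\eqref{e:wall}, so we study \eqref{e:main} on $\R^2$.

\paragraph{Characteristics.} Near $U_0$ the matrix $F'$ is invertible, and there is a smooth basis
$r_k(U)$, $k\in\{+,-,u,\theta\}$, with $G'r_k=\lambda_kF'r_k$. Here $\lambda_u=\lambda_\theta=0$, and
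$r_u,r_\theta$ are the coordinate vectors of $u,\theta$. The acoustic vectors $r_\pm$ are normalized
to have pressure component $1$, and $\lambda_\pm(U_0)=\pm\lambda_0$ with
$\lambda_0=\rho_0u_0/\sqrt{M^2-1}$. The acoustic fields are genuinely nonlinear,
$\pm\rmd\lambda_\pm r_\pm>0$. Let $l_k$ be the row vectors dual to the basis $F'r_k$. Then
$l_kG'=\lambda_kl_kF'$, and
\begin{equation}\label{e:l}
l_u=\frac{(-p,1,w,0)}{1+w^2},\qquad l_\theta=\frac{(0,0,0,1)-u(-p,1,w,0)}{c_p}.
\end{equation}

By \eqref{e:piola}, the linearization of \eqref{e:main} at $U_0$ is equivalent to that of
\eqref{e:ns}, with $x_2=\tau_0y$. In the variables $(x_1,x_2)$, and for suitably scaled perturbations
$(r,\bv,t)$ of density, velocity, and temperature, the linearized operator is
\begin{equation}\label{e:sym}
\begin{pmatrix}
u_0\partial_{x_1}r+a_0\dv\bv\\
u_0\partial_{x_1}\bv+a_0\nabla r+b_0\nabla t-\nu\Delta\bv-\nu'\nabla\dv\bv\\
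u_0\partial_{x_1}t+b_0\dv\bv-\nu''\Delta t
\end{pmatrix},
\end{equation}
with $a_0^2=R\theta_0$, $b_0^2=(\gamma-1)R\theta_0$, $\nu,\nu''>0$, and $\nu'\geq0$. Its first line
is a multiple of the first line of the linearization of \eqref{e:main}. Define the effective viscosities
\[
b_{km}=l_k\big(B^{22}-\lambda_k(B^{12}+B^{21})+\lambda_k^2B^{11}\big)r_m .
\]
At states with $w=0$ we have
\begin{equation}\label{e:b}
b_{++},\,b_{--}>0,\qquad b_{uu}=\mu/\tau,\qquad b_{\theta\theta}=\kappa/(c_p\tau),\qquad
b_{u\theta}=b_{\theta u}=0 .
\end{equation}
The equalities follow from \eqref{e:l}. For the inequalities, note that \eqref{e:sym} is symmetric,
and that the coefficient of $\partial_{x_1}$ is positive definite because $M>1$. In that form of the
system, $l_\pm$ is therefore a positive multiple of $r_\pm^T$. The viscous quadratic form is positive
on $r_\pm$, which has a nonzero velocity component.

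\subsection{Farfield patterns}\label{s:22}

\paragraph{Shock layers.} A planar layer is a function of $\xi=y-sx$, where $s$ is the mass flux
through the layer per unit length in $x$. Let $S_\rmr(y-s_\rmr x)$ be the reflected layer, and let
$S_\rmi(y-s_\rmi x)$ be the mirror image of the incident one. Both belong to the family $+$, and
\[
S_\rmi(+\infty)=U_0,\quad S_\rmi(-\infty)=\cR U_1,\qquad S_\rmr(+\infty)=U_1,\quad S_\rmr(-\infty)=U_2 .
\]
We translate them so that the pressure at $\xi=0$ is the mean of its limits. The standard expansion
of weak shocks gives
\begin{equation}\label{e:weak}
s_\rmi,s_\rmr=\lambda_0+O(\eps),\qquad c\eps\leq\lambda_+(U_2)-s_\rmr\leq C\eps,\qquad
J:=F(U_2)-F(U_1)=\eps R_++O(\eps^2),
\end{equation}
where $R_k=F'(U_2)r_k(U_2)$. The next lemma is the classical Burgers approximation of weak layers;
see \cite{MP,Pe} for the method.

\begin{Lemma}[Weak layers]\label{l:prof}
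Let $k_0=\rmd\lambda_+r_+/(2b_{++})$, evaluated at $U_0$, and
$\varphi(t)=\frac{k_0}{4}\cosh^{-2}(k_0t/2)$. There is $c_1\in(0,k_0)$ such that, for
$S=S_\rmi,S_\rmr$ and any fixed $n\geq0$,
\[
\big|\partial_\xi^n\big(S'(\xi)+\eps^2\varphi(\eps\xi)r_+(U_0)\big)\big|\lesssim\eps^{3+n}\rme^{-c_1\eps|\xi|}.
\]
\end{Lemma}
\begin{proof}
The profile equation $Q-sP=\mathrm{const}$ reduces to Gilbarg's planar system for normal velocity and
temperature. This system depends smoothly on the state ahead of the shock and on the pressure jump.
At zero jump its linearization has zero determinant and nonzero trace. The layer therefore lies on a
one-dimensional center manifold, of any prescribed finite smoothness jointly in the parameters. This
curve has tangent $r_+(U_0)+O(\eps)$ and can be parametrized by $p$. The reduced equation is
$p'=k(p)(p-p_{\mathrm{ahead}})(p-p_{\mathrm{behind}})$, and applying $l_+$ to the profile equation
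shows that $k=k_0+O(\eps)$. With $p=p_{\mathrm{ahead}}+(p_{\mathrm{behind}}-p_{\mathrm{ahead}})q$ and
$t=\eps\xi$ we obtain
\[
\frac{\rmd q}{\rmd t}=-\big(k_0+\eps k_1(q,\eps)\big)q(1-q),\qquad q(0)=\tfrac12,
\]
with $k_1$ bounded together with its derivatives. Separation of variables shows that $q$ and its
derivatives differ from their values at $\eps=0$ by $O(\eps\rme^{-k_0|t|/2})$. This gives the claim.
\end{proof}

\paragraph{Farfield patterns upstream and downstream.} For a shift $\sigma=O(1)$, set
\begin{align*}
U^\rmin&=S_\rmi(y-s_\rmi x)+\cR S_\rmi(-y-s_\rmi x)-U_0,\\
U^\rmout&=S_\rmr(y-s_\rmr x-\sigma)+\cR S_\rmr(-y-s_\rmr x-\sigma)-U_2 .
\end{align*}
Let $\cF^\rmin=(P^\rmin,Q^\rmin)$ be the sum of the fluxes of the two incoming layers minus
$\cF(U_0)$, and define $\cF^\rmout$ in the same way. Both fields are divergence free.

We call a function a \emph{core term} if its derivatives of order $n\geq 0$ are
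$O(\eps^{2+n}\rme^{-c\eps(|x|+|y|)})$. Only finitely many $n$ will matter. The difference
$\cF(U^\rmin)-\cF^\rmin$ is bounded by the product of the deviations of the two layers from $U_0$,
so it is a core term on $x\leq1/\eps$. Likewise, $\cF(U^\rmout)-\cF^\rmout$ is a core term on
$x\geq-1/\eps$. Since $U^\rmout-U^\rmin$ vanishes at $y=\pm\infty$, Lemma \ref{l:prof} shows that it
is a core term on $|x|\leq1/\eps$. The same then holds for $\cF^\rmout-\cF^\rmin$.

\paragraph{Farfield pattern along the wall.} For $x\geq-1/\eps$ put
\[
X=x+2\eps^{-2},\qquad \eta=y/\sqrt X,\qquad \Lambda=X+y^2,
\]
and define the wake
\[
V^\rmw=\sum_{k=u,\theta}V^\rmw_kr_k,\qquad V^\rmw_k=\frac{m_k}{\sqrt{4\pi d_kX}}\,\rme^{-\eta^2/(4d_k)}.
\]
Since $\partial_xV^\rmw_k=d_k\partial_y^2V^\rmw_k$, the field
$\cE^\rmw=\sum_{k=u,\theta}(V^\rmw_kR_k,\,-d_k\partial_yV^\rmw_kR_k)$ is divergence free.

\begin{Lemma}[Selection of shift and wake]\label{l:sel}
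There is a unique triple $(\sigma,m_u,m_\theta)$ such that
\begin{equation}\label{e:sel}
\int_\R(P^\rmout-P^\rmin)\,\rmd y+m_uR_u+m_\theta R_\theta=0\qquad\text{for all }x.
\end{equation}
It satisfies $|\sigma|\lesssim1$ and $|m_u|+|m_\theta|\lesssim\eps$.
\end{Lemma}
\begin{proof}
The integral does not depend on $x$, because $\cF^\rmout-\cF^\rmin$ is divergence free and decays as
$|y|\to\infty$. It equals $\mathfrak m+\sigma(I+\cJ)J$, where $\mathfrak m$ is its value at $\sigma=0$.
Evaluating at $x=0$ gives $\mathfrak m=O(\eps)$. By symmetry, all terms in \eqref{e:sel} lie in the
three-dimensional space fixed by $\cJ$. This space has the basis $R_++R_-$, $R_u$, $R_\theta$, and
$(I+\cJ)J=\eps(R_++R_-)+O(\eps^2)$ by \eqref{e:weak}. The claim follows.
\end{proof}

\paragraph{Patching.} We fix these values of $\sigma,m_u,m_\theta$. Let $\chi$ be smooth and
nondecreasing, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. Set
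\[
\chi_\eps=\chi(\eps x),\qquad \bar U=(1-\chi_\eps)U^\rmin+\chi_\eps U^\rmout .
\]
Let $\xi_\pm=\pm y-s_\rmi x$ for $x\leq0$ and $\xi_\pm=\pm y-s_\rmr x$ for $x\geq0$, and put
\[
\varphi_\pm=\varphi(\eps\xi_\pm),\qquad e_\pm=\rme^{-c_1\eps|\xi_\pm|/2},\qquad e=e_++e_-.
\]
Then $\bar U-U_0=O(\eps)$, and all derivatives of $\bar U$ are $O(\eps^2e)$. By Lemma \ref{l:prof},
with $r_\pm=r_\pm(U_0)$,
\begin{equation}\label{e:dU}
\partial_y\bar U=-\eps^2(\varphi_+r_+-\varphi_-r_-)+O(\eps^3e),\qquad
\partial_x\bar U=\lambda_0\eps^2(\varphi_+r_++\varphi_-r_-)+O(\eps^3e).
\end{equation}

\subsection{Main results and asymptotics}\label{s:23}

Perturbations $V$ of the state are measured in $\cH^n=H^n\times(H^{n+1})^3$, so that the pressure has
one derivative less than the other components. Fluxes $g=(g^1,g^2)$ are measured in $\cG^n$, where
$g^2_1\in H^{n+1}$ and the other seven components lie in $H^n$. All these spaces are over $\R^2$.
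We abbreviate $\cH=\cH^3$ and $\cG=\cG^3$.

Low frequencies require a further norm. Fix $\alpha\in(0,1/4]$, to be chosen in Section \ref{s:3}
independently of $\eps$, and define
\[
q_+=q_-=\eps^2e+\langle y\rangle^{-1-\alpha},\qquad q_u=q_\theta=q_0:=\eps^2e+\langle y\rangle^{-2},
\]
\[
\|z\|_Z=\|z\|_{L^\infty}+\|z\|_{L^\infty_xL^2_y}+\sum_k\|q_k^{1/2}z_k\|,\qquad z=(z_+,z_-,z_u,z_\theta).
\]
The \emph{characteristic components} of a flux $g$ are $f_k=l_k(\bar U)(g^2-\lambda_k(\bar U)g^1)$.
We set
\[
\|g\|_*=\sup_{\|z\|_Z\leq1}\sum_k\int_{\R^2}|f_kz_k| .
\]
To estimate $\|g\|_*$, one may bound each $|f_k|$ by a sum of functions $f$, and measure each $f$ in
any one of the norms
\begin{equation}\label{e:three}
\|f\|_{L^1},\qquad \|f\|_{L^1_xL^2_y},\qquad \|q_k^{-1/2}f\| .
\end{equation}
Finally, let
\[
\beta=\eps^{3/2},\qquad \varrho(x)=(1+\rme^{-x})^\beta,\qquad \|g\|_\cY=\|\varrho g\|_\cG+\|\varrho g\|_* .
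\]
The linearization of \eqref{e:main} at $\bar U$, written with a flux potential $W$, is
\[
\sL(V,W)=\cF'(\bar U)V+\nabla^\perp W .
\]

\begin{Theorem}[Linear solvability]\label{t:lin}
For small $\eps$ there is a linear map that assigns to each symmetric $g$ with $\|g\|_\cY<\infty$
a symmetric solution of $\sL(V,W)=g$, with
\[
\|\varrho V\|_\cH+\|\varrho\,\partial_yW\|_{H^3}+\|\varrho W\|_{L^\infty_xL^2_y}\lesssim\|g\|_\cY .
\]
\end{Theorem}

\begin{Theorem}[Refined asymptotics and uniqueness]\label{t:2}
For small $\eps$, equation \eqref{e:main} has a symmetric classical solution $U$ on $\R^2$ with the
following properties.
\begin{enumerate}
\item $U=\bar U+\chi_\eps V^\rmw+V^{\mathrm{rad}}+V$, where $\|\varrho V\|_\cH\lesssim\eps^{1/2}$. The
term $V^{\mathrm{rad}}$ vanishes for $x\leq0$ and satisfies
$|V^{\mathrm{rad}}|\leq C(\eps)(\Lambda^{-3/4}+X^{-1/2}e)$.
\item $\sup|U-\bar U|\lesssim\eps^{5/4}$.
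\item There is $c_*>0$, independent of $\eps$, such that $U$ is the only Lipschitz weak solution of
\eqref{e:main}, symmetric or not, with
\[
\sup\big(|U-U_0|+|\nabla U|\big)\leq c_*\eps^{3/4},\qquad \rme^{-\beta x}(U-U^\rmin)\in H^1(\R^2).
\]
\end{enumerate}
\end{Theorem}

The class in the last statement prescribes no limit as $x\to+\infty$. In this sense the incident layer
selects the reflected layer, its shift, and the wake.

\section{The reflection as a perturbation of its farfield}\label{s:3}

In this section we prove Theorem \ref{t:2}, using the linear results of Section \ref{s:4}. We first
compute the residual of the wake and cancel its slowly decaying part. We then solve for the core by
a contraction argument. We write $\Gamma=\rme^{-c\eta^2}$, where $c$ may decrease from line to line.

\paragraph{The residual of the wake.} The symmetric field
\[
\cE_0=(1-\chi_\eps)\cF^\rmin+\chi_\eps(\cF^\rmout+\cE^\rmw)
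-\Big(0,\ \partial_x\chi_\eps\int_{-\infty}^y\big(P^\rmout-P^\rmin+F'(U_2)V^\rmw\big)\rmd y'\Big)
\]
is divergence free. Its last term is a core term, because the integral vanishes at $y=+\infty$ by
\eqref{e:sel}.

Write $V^\rmw=X^{-1/2}\phi(\eta)$, and note that $G(U_2+V^\rmw)=G(U_2)$ by \eqref{e:struct}. Taylor
expansion at $U_2$ gives
\[
\cF(U_2+V^\rmw)-\cF(U_2)-\cE^\rmw=X^{-1}h(\eta)+O(\eps X^{-3/2}\Gamma),
\]
\[
h^1=\tfrac12F''(\phi,\phi)-B^{12}\phi',\qquad h^2=\sum_{k=u,\theta}(d_kR_k-B^{22}r_k)\phi_k' .
\]
Thus $h=O(\eps\Gamma)$. Let $h_k=l_k(h^2-\lambda_kh^1)$, with $l_k,\lambda_k$ taken at $U_2$. By
\eqref{e:b}, $h_u=h_\theta=0$.

On $|x|\leq1/\eps$ the wake is a core term. On $x\geq1/\eps$ its product with $\bar U-U_2$ is a core
term. Indeed, $\bar U-U_2$ is exponentially small in $\eps x$ where $|y|\leq\lambda_0x/2$, and
$\eta^2\geq c\eps|y|-C$ elsewhere. We conclude that
\begin{equation}\label{e:res0}
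\cF(\bar U+\chi_\eps V^\rmw)-\cE_0=\text{core terms}+\chi_\eps X^{-1}h(\eta)+\chi_\eps\,O(\eps X^{-3/2}\Gamma).
\end{equation}
Each derivative of the last two terms gains a factor $\eps$. The term $X^{-1}h$ decays too slowly to
have finite norm $\|\cdot\|_*$.

\paragraph{Sound emitted by the wake.} We cancel this term for $x\geq 2L$, where $L=\eps^{-N}$ and
$N\geq4$ will be chosen below. All estimates in this paragraph and the next are for $x\geq L$. The
letter $K$ denotes quantities bounded by $C\eps^{-N_0}$, with $N_0$ \emph{independent of $N$}. Bounds
involving $K$ also hold for derivatives of the function being estimated.

Write $\lambda=\lambda_+(U_2)$ and $s=s_\rmr$. In the sector $|y|\leq sX$ we have
$X-|y|/\lambda\geq c\eps X$ and $X\leq\Lambda\lesssim X^2$. Let $\Theta(t,y)$ solve
$\Theta_t=\Theta_{yy}$ with $\Theta(0,y)=\mathrm{sign}(y)|y|^{-1/2}$. The heat kernel representation gives
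\[
|\partial_t^m\partial_y^n\Theta|\lesssim(t+y^2)^{-\frac14-m-\frac n2},\qquad
\Theta(t,y)=y^{-1/2}+O(ty^{-5/2})\quad\text{for }y>0.
\]
With $\Phi(\eta)=-\lambda^{-1}\int_{-\infty}^\eta h_+$ and constants $A_+,A_u,A_\theta$, define
\begin{gather*}
z_+=(X-y/\lambda)^{-1/2}\big(A_++\Phi(\eta)\big),\qquad z_-(x,y)=-z_+(x,-y),\qquad
z_k=A_k\Theta(d_kX,y)\quad(k=u,\theta),\\
W^\rms=\sum_kz_kR_k,\qquad V^\rms=\sum_k\partial_yz_k\,r_k(U_2).
\end{gather*}
The constants are chosen such that, at the shock, $W^\rms$ is the potential of a small displacement
of the layer. That is, we require for some $\vartheta\in\R$
\begin{equation}\label{e:scat}
\frac{A_++\Phi(\infty)}{\sqrt{1-s/\lambda}}R_+-\frac{A_+}{\sqrt{1+s/\lambda}}R_-
+\frac{A_uR_u+A_\theta R_\theta}{\sqrt s}=\vartheta J .
\end{equation}
Write $J=\sum_kJ_kR_k$. Eliminating $A_+$ from the acoustic components of \eqref{e:scat} gives
\[
\vartheta\Big(J_+\sqrt{1-s/\lambda}+J_-\sqrt{1+s/\lambda}\Big)=\Phi(\infty)=O(\eps).
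\]
By \eqref{e:weak}, the bracket is at least $c\eps^{3/2}-C\eps^2>0$. Hence \eqref{e:scat} has a unique
solution, with $\vartheta=O(\eps^{-1/2})$ and $A_+,A_u,A_\theta=O(\eps^{3/2})$.

In the sector we have
\[
V^\rms=O(K\Lambda^{-3/4}),\qquad \nabla V^\rms=O(K\Lambda^{-5/4}),\qquad
\nabla\partial_yz_\pm=O(KX^{-3/2}\Gamma+KX^{-5/2}),
\]
and
\[
(\partial_x+\lambda\partial_y)z_+=(X-y/\lambda)^{-1/2}\Big(\frac{\lambda}{\sqrt X}-\frac{\eta}{2X}\Big)\Phi'(\eta)
=-X^{-1}h_++O(KX^{-3/2}\Gamma).
\]
The corresponding identity for $z_-$ follows by symmetry. Consider
$g^\rms=\cF'(U_2)V^\rms+\nabla^\perp W^\rms+X^{-1}h$. Its characteristic components, formed at $U_2$, are
\[
f^\rms_k=(\partial_x+\lambda_k\partial_y)z_k+X^{-1}h_k-l_k(B^{2j}-\lambda_kB^{1j})\partial_jV^\rms .
\]
For $k=u,\theta$, the terms containing $\partial_xz_k$, $\partial_y^2z_u$, and $\partial_y^2z_\theta$
cancel, by \eqref{e:b} and the heat equation. Therefore
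\begin{equation}\label{e:gs}
g^\rms=O(K\Lambda^{-1}),\qquad f^\rms_\pm=O(K\Lambda^{-5/4}),\qquad
f^\rms_u,f^\rms_\theta=O(KX^{-1/2}\Lambda^{-1}).
\end{equation}

\paragraph{Matching across the reflected layer.} Let $S=S_\rmr(y-sx-\sigma)$ and
$\zeta_\pm=1-\chi(\xi_\pm-\sigma)$. The support of $\zeta_+\zeta_-$ lies in the sector. Set
\[
V^\ell=\vartheta X^{-1/2}\partial_yS,\qquad W^\ell=\vartheta X^{-1/2}\big(P(S)-F(U_1)-\zeta_+J\big).
\]
Both are $O(KX^{-1/2}e_+^2)$. Define
\[
(V^\rmc,W^\rmc)=\zeta_+\zeta_-(V^\rms,W^\rms)+(V^\ell,W^\ell)+\text{mirror image of }(V^\ell,W^\ell).
\]
Then
\begin{equation}\label{e:Vc}
V^\rmc=O\big(K\Lambda^{-3/4}+KX^{-1/2}e\big),\qquad \nabla V^\rmc=O\big(K\Lambda^{-5/4}+KX^{-1/2}e\big).
\end{equation}
We claim that
\begin{equation}\label{e:match}
\sL(V^\rmc,W^\rmc)=\zeta_+\zeta_-\big(\cF'(U_2)V^\rms+\nabla^\perp W^\rms\big)+O(KX^{-3/2}e).
\end{equation}
Since $S$ solves \eqref{e:main}, we have $\cF'(S)\partial_yS+\nabla^\perp P(S)=0$. The remaining
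errors in \eqref{e:match} are of four types, together with their mirror images.
\begin{itemize}
\item The term $(\nabla^\perp\zeta_+)(W^\rms-\vartheta X^{-1/2}J)$. On its support $y=sX+O(\eps^{-2})$,
so it is $O(KX^{-3/2})$ by \eqref{e:scat}.
\item Terms in which $\partial_x$ falls on the factor $X^{-1/2}$ of $V^\ell$ or $W^\ell$.
\item Products of $V^\rms$ with $\nabla\zeta_+$ or with $\zeta_+\zeta_-(\bar U-U_2)$. These are
$O(K\Lambda^{-3/4}e^2)$.
\item Products of $V^\ell$ with $\bar U-S$.
\end{itemize}
In the last two types the factors may carry one derivative. At every point, either $\Lambda\gtrsim X^2$
or $e\lesssim\rme^{-c\eps X}$. Also $e_+|\bar U-S|\lesssim\rme^{-c\eps X}$. This proves \eqref{e:match}.

\paragraph{Farfield-core decomposition.} With $\chi_L=\chi(2x/L-3)$, set
\[
V^{\mathrm{rad}}=\chi_LV^\rmc,\qquad V^\rma=\chi_\eps V^\rmw+V^{\mathrm{rad}},\qquad U^\rma=\bar U+V^\rma,
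\]
\[
\cE=\cE_0-\nabla^\perp(\chi_LW^\rmc),\qquad g^\rma=\cF(U^\rma)-\cE .
\]
All these objects are symmetric, and $\dv\cE=0$.

\begin{Lemma}[Size of the residual]\label{l:res}
Let $N$ be a sufficiently large number, independent of $\eps$, and let $\alpha=1/N$. Then $V^\rma$ and
its derivatives are $O(\min\{\eps^2,\eps q_0^{1/2}\})$, and
\[
\|\varrho g^\rma\|_*\lesssim\eps^{1/2},\qquad \|\varrho g^\rma\|_\cG\lesssim\eps,\qquad
\|\nabla g^\rma\|_\cG\lesssim\eps^2 .
\]
\end{Lemma}
\begin{proof}
The wake is $O(\eps\Lambda^{-1/2})$, and $V^{\mathrm{rad}}=O(KL^{-1/4}q_0^{1/2})$ by \eqref{e:Vc}.
This gives the first claim when $N$ is large. By \eqref{e:res0}, $g^\rma$ is the sum of the five
contributions below. The weight $\varrho$ is bounded on the supports of all but the first.

\emph{(1) Core terms.} Since $\beta\ll\eps$, these remain core terms after multiplication by $\varrho$.
They are $O(\eps^{1/2})$ in $L^1_xL^2_y$ and $O(\eps)$ in $\cG$, and their gradients are $O(\eps^2)$ in $\cG$.

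\emph{(2) The terms $\chi_\eps O(\eps X^{-3/2}\Gamma)$ and $\chi_\eps(1-\chi_L)X^{-1}h$.} Both are
$O(\eps^{3/2})$ in $\cG$, with gradients $O(\eps^{5/2})$. The first is $O(\eps^{3/2})$ in $L^1_xL^2_y$.
For the second, $f_u$ and $f_\theta$ are bounded by core terms, because $h_u=h_\theta=0$. Moreover,
\[
\|q_\pm^{-1/2}f_\pm\|^2\lesssim\eps^2\int_1^{3L}X^{\alpha/2-1}\,\rmd X\lesssim\eps^2L^{\alpha/2}=\eps^{3/2}.
\]

\emph{(3) The term $\chi_L(\sL(V^\rmc,W^\rmc)+X^{-1}h)$.} By \eqref{e:gs} and \eqref{e:match}, this flux
$g$ and its characteristic components satisfy
\begin{equation}\label{e:good}
|g|\leq K\big(\Lambda^{-1}+X^{-1}e\big),\quad
|f_\pm|\leq K\big(\Lambda^{-5/4}+X^{-1}e\big),\quad
|f_u|+|f_\theta|\leq K\big(X^{-1/2}\Lambda^{-1}+X^{-1}e\big).
\end{equation}
Here we used that $\Gamma$ decays faster than any power of $\Lambda$ where $\zeta_+\zeta_-\neq1$, and
that forming the components at $\bar U$ in place of $U_2$ costs $O(K\Lambda^{-1}e)$ on the support
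of $\zeta_+\zeta_-$. On $x\geq L$,
\[
\|\Lambda^{-1}\|+\|X^{-1/2}\Lambda^{-1}\|_{L^1_xL^2_y}\lesssim L^{-1/4},\quad
\|\langle y\rangle^{\frac{1+\alpha}2}\Lambda^{-5/4}\|\lesssim L^{\frac{\alpha-1}{4}},\quad
\|q_0^{-1/2}X^{-1}e\|\leq KL^{-1/2}.
\]
By \eqref{e:three}, all three norms of this contribution are at most $KL^{-1/8}$.

\emph{(4) The quadratic term $\cF(U^\rma)-\cF(\bar U+\chi_\eps V^\rmw)-\cF'(\bar U)V^{\mathrm{rad}}$.}
It is supported in $x\geq L$ and is $O(K\Lambda^{-5/4}+KX^{-1}e)$ by \eqref{e:Vc}. The components
$f_u,f_\theta$ involve only the flux $Q$. By \eqref{e:struct}, $G$ is unaffected by $V^\rmw$, so it
contributes $O(|V^\rmc|^2)$. Each viscous term contains a derivative of $V^\rmw$, $V^{\mathrm{rad}}$,
or $\bar U$. Hence $f_u,f_\theta=O(K\Lambda^{-3/2}+KX^{-1}e)$, and \eqref{e:good} holds for this term too.

\emph{(5) The commutator $\partial_x\chi_L\,(-B^{11}V^\rmc,\ W^\rmc-B^{21}V^\rmc)$.} It is supported in
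$L\leq x\leq2L$, and $|\partial_x\chi_L|\lesssim L^{-1}$. Since $\Phi$ and the $A_k$ are $O(\eps)$, the
formulas for $z_k$ give
\[
\|W^\rmc(x,\cdot)\|_{L^2_y}+\|V^\rmc(x,\cdot)\|_{L^2_y}\lesssim\eps\sqrt{\log L}+KL^{-1/2}
\]
on this interval. The same bound holds for the commutator in $L^1_xL^2_y$. Its Sobolev norms are at
most $KL^{-1/2}\sqrt{\log L}$.

It remains to choose $N$ so large that $KL^{-1/8}\lesssim\eps^2$ in each of these finitely many estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
\emph{Existence.} We seek $U=U^\rma+V$ and $W$ with
\begin{equation}\label{e:total}
\cF(U)=\cE-\nabla^\perp W,
\end{equation}
which implies \eqref{e:main}. This equation reads
\[
\sL(V,W)=-g^\rma-\cN(V),\qquad \cN(V)=\cF(U^\rma+V)-\cF(U^\rma)-\cF'(\bar U)V .
\]
Write $|V|_1=|V|+|\nabla V|$. We have $\cN(0)=0$ and, by Lemma \ref{l:res},
\[
|\cN(V)-\cN(\tilde V)|\lesssim\big(\eps q_0^{1/2}+|V|_1+|\tilde V|_1\big)|V-\tilde V|_1 .
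\]
We measure the term with $\eps q_0^{1/2}$ in the third norm of \eqref{e:three}, using $q_0\leq q_k$, and
the others in $L^1$. By \eqref{e:struct}, $\cN$ contains no derivative of the pressure, and $\cN^2_1=0$.
Since $H^3(\R^2)$ is an algebra and $\varrho\geq1$, we obtain for small $V,\tilde V$
\[
\|\cN(V)-\cN(\tilde V)\|_\cY\lesssim\big(\eps+\|\varrho V\|_\cH+\|\varrho\tilde V\|_\cH\big)\|\varrho(V-\tilde V)\|_\cH .
\]
Theorem \ref{t:lin}, Lemma \ref{l:res}, and the contraction principle now give a symmetric solution with
$\|\varrho V\|_\cH\lesssim\eps^{1/2}$. By Sobolev embedding, $p\in C^1$ and $w,u,\theta\in C^2$.

\emph{The uniform bound.} We have $\dv(\cF'(U_0)V-\tilde g)=0$, where
\[
\tilde g=-g^\rma-\big[\cF(U^\rma+V)-\cF(U^\rma)-\cF'(U_0)V\big].
\]
Since $\|\tilde g\|_\cG\lesssim\eps+(\eps+\|V\|_\cH)\|V\|_\cH\lesssim\eps$, Lemma \ref{l:four} gives
$\|\nabla V\|_{\cH^2}\lesssim\eps$. Now differentiate the bracket. If the derivative falls on $U^\rma$,
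we gain a factor $\eps^2$. Otherwise we obtain $\nabla V$, or second derivatives of the last three
components of $V$, times a multiplier on $H^2$ of norm
$O(\eps+\|V\|_{L^\infty}+\|\nabla V\|_{\cH^2})$. Hence
$\|\nabla\tilde g\|_{\cG^2}\lesssim\eps^2+\eps\|V\|_{L^\infty}$. Lemma \ref{l:four}, applied to
$\nabla V$, gives the same bound for $\|\nabla^2V\|$. By Agmon's inequality,
\[
\|V\|_{L^\infty}^2\lesssim\|V\|\,\|\nabla^2V\|\lesssim\eps^{5/2}+\eps^{3/2}\|V\|_{L^\infty}.
\]
Thus $\|V\|_{L^\infty}\lesssim\eps^{5/4}$, while $V^\rma=O(\eps^2)$.

\emph{Uniqueness.} These bounds give $|U-U_0|+|\nabla U|\lesssim\eps$. The difference $U^\rma-U^\rmin$
vanishes for $x\leq-1/\eps$, and its Sobolev norms on vertical lines grow at most polynomially. So $U$
belongs to the stated class. Let $\tilde U$ be another solution in this class, and set
\begin{gather*}
V_\beta=\rme^{-\beta x}(\tilde U-U),\qquad
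W_\beta=-(\partial_x+\beta)^{-1}\big[\rme^{-\beta x}(Q(\tilde U)-Q(U))\big]\in L^2,\\
g_\beta=-\rme^{-\beta x}\big[\cF(\tilde U)-\cF(U)-\cF'(U_0)(\tilde U-U)\big].
\end{gather*}
Both solutions satisfy \eqref{e:main}, so $\sL^0_\beta(V_\beta,W_\beta)=g_\beta$ for the operator of
Lemma \ref{l:const}. By \eqref{e:struct}, $\|g_\beta\|_{\cG^0}\lesssim c_*\eps^{3/4}\|V_\beta\|_{\cH^0}$.
Since $\beta^{-1/2}=\eps^{-3/4}$, that lemma yields $\|V_\beta\|_{\cH^0}\leq Cc_*\|V_\beta\|_{\cH^0}$.
Hence $\tilde U=U$ if $c_*$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Set $x_1=x$ and $x_2=\int_0^y\tau(U(x,y'))\,\rmd y'$. Since $\tau_x=w_y$ and $w(x,0)=0$, we have
$\partial_xx_2=w$. This defines a $C^2$-diffeomorphism of the half plane, which inverts the
transformation of Section \ref{s:21}. We obtain a classical solution of \eqref{e:ns}--\eqref{e:wall}.
It tends to $U_1$ as $x_2\to\infty$, locally uniformly in $x_1$.

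Let $x\to+\infty$ and $\xi=y-s_\rmr x-\sigma$. Then $U-S_\rmr(\xi)\to0$, uniformly in $y\geq0$. By
Theorem \ref{t:lin}, $W(x,\cdot)$ is bounded in $L^2_y$ and $\partial_yW(x,\cdot)\to0$ in $L^2_y$.
Therefore $W\to0$ uniformly in $y$, and the same is true for $W^\rmc$. The first component of $P$ is
$\tau$. Integrating this component of \eqref{e:total} in $y$ gives, uniformly in $y\geq0$,
\[
x_2=\tau_2s_\rmr x+n(\xi)+\int_0^y\big(F'(U_2)V^\rmw\big)_1\rmd y'+\mathrm{const}+o(1),\qquad
n(\xi)=\int_0^\xi\tau(S_\rmr).
\]
Here $\tau_2s_\rmr=t_\rmr$, and $S_\rmr(\xi)=\Sigma_\rmr(n(\xi))$ for a suitable translate of
$\Sigma_\rmr$. The wake integral is bounded, and it converges to a constant uniformly in
$y\geq s_\rmr x/2$. For $0\leq y\leq s_\rmr x/2$, both functions compared in \eqref{e:lim} tend to $U_2$.
This proves the second limit in \eqref{e:lim}. The first follows in the same way, with no wake present.

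On $y=0$, the trace of $V$ is square integrable, $V^{\mathrm{rad}}=O(x^{-3/4})$ for fixed $\eps$, and
$\bar U-U_2$ decays exponentially. This gives \eqref{e:wallwake}. Formula \eqref{e:flux} is derived
from \eqref{e:sel} in Section \ref{s:51}.
\end{proof}

\section{Solvability of the linearized equation}\label{s:4}

We now prove Theorem \ref{t:lin}. Section \ref{s:41} controls derivatives by Fourier analysis at the
uniform flow. Section \ref{s:42} contains the main estimate, in a family of weighted spaces. In
Section \ref{s:43} we continue invertibility along this family.

\subsection{The linearization at the uniform flow}\label{s:41}

The following lemma is a steady form of the coupling mechanism of Shizuta and Kawashima \cite{ShK}.

\begin{Lemma}\label{l:four}
Let $n\geq1$, $V\in\cH^n$, $g\in\cG^n$, and $\dv(\cF'(U_0)V-g)=0$. Then
$\|\nabla V\|_{\cH^{n-1}}\lesssim\|g\|_{\cG^n}$.
\end{Lemma}
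\begin{proof}
We use the form \eqref{e:sym} and take Fourier transforms, with dual variable $\omega$. Write
$Y=(r,Y')$, $Y'=(\bv,t)$, for the transformed unknown, and $\mathsf f=(\mathsf f_1,\mathsf f')$ for the
transformed right-hand side. Then
\[
|\mathsf f|\lesssim|\omega||\hat g|,\qquad |\mathsf f_1|\lesssim|\omega_1||\hat g^1_1|+|\omega||\hat g^2_1| .
\]
The real part of the scalar product with $Y$ gives $|\omega|^2|Y'|^2\lesssim|\mathsf f||Y|$. For bounded
$\omega$, the momentum equation gives $|\omega||r|\lesssim|\mathsf f|+|\omega||Y'|$. Hence
$|\omega|^2|Y|\lesssim|\mathsf f|$, and $|\omega||Y|\lesssim|\hat g|$ on bounded sets of $\omega$.

For large $|\omega|$, the last two lines of \eqref{e:sym} give
$|\omega||Y'|\lesssim|r|+|\omega|^{-1}|\mathsf f'|$. The scalar product of the momentum equation with
$\rmi\omega$ then shows that
\[
\rmi\omega\cdot\bv=\frac{a_0r}{\nu+\nu'}+O\Big(\frac{|r|+|\mathsf f'|}{|\omega|}\Big).
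\]
Inserting this into the first line, we find
\[
\Big(\rmi u_0\omega_1+\frac{a_0^2}{\nu+\nu'}\Big)r=\mathsf f_1+O\Big(\frac{|r|+|\mathsf f'|}{|\omega|}\Big).
\]
It follows that $|r|+|\omega||Y'|\lesssim|\hat g|+|\omega||\hat g^2_1|$. Plancherel's theorem completes
the proof.
\end{proof}

\subsection{An a priori estimate on the whole plane}\label{s:42}

For $0<\beta'\leq\beta$ consider the weight
\[
\varrho_{\beta'}=(1+\rme^x)^{-\beta'}\varrho,\qquad
\delta(x)=-\frac{\partial_x\varrho_{\beta'}}{\varrho_{\beta'}}=\frac{\beta+\beta'\rme^x}{1+\rme^x}.
\]
We have $\beta'\leq\delta\leq\beta$, the derivatives of $\delta$ are $O(\delta)$, and
$\varrho_\beta=\rme^{-\beta x}$. The conjugate operator $\sL_{\beta'}=\varrho_{\beta'}\sL\varrho_{\beta'}^{-1}$
is obtained by replacing $\partial_x$ with $\partial_x+\delta$ where it acts on $V$ and $W$. It is
bounded from $\cH\times\cW$ to $\cG$, where $\cW=\{W\in H^4:\ \partial_xW_1\in H^4\}$, and it depends
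continuously on $\beta'$.

\begin{Proposition}[Energy estimate]\label{p:en}
Let $(V,W)\in\cH\times\cW$ and $\sL_{\beta'}(V,W)=g$. Let $f_k$ be the characteristic components of $g$,
and set
\[
z_k=l_k(\bar U)W,\qquad D^2=\|V\|^2+\int_{\R^2}(\eps^2e+\delta)|W|^2,\qquad
\mathcal I=\sum_k\int_{\R^2}|f_kz_k| .
\]
For small $\eps$, and uniformly in $\beta'$,
\begin{equation}\label{e:en}
D^2+\|V\|_\cH^2+\|\nabla W\|_{H^3}^2\lesssim\|g\|_\cG^2+\mathcal I .
\end{equation}
The same estimate holds with $\bar U$ replaced by $U_0$ and $e$ replaced by $0$.
\end{Proposition}
\begin{proof}
\emph{Step 1: derivatives are small.} We have $\cF'(U_0)V+\nabla^\perp W=g-(0,\delta W)-\mathcal PV$,
where $\mathcal P:\cH\to\cG$ has norm $O(\eps)$ by \eqref{e:struct}. Lemma \ref{l:four} and the equation give
\[
\|\nabla V\|_{\cH^2}\lesssim\|g\|_\cG+\eps\|V\|_\cH+\|\delta W\|_{H^4},\qquad
\|\nabla W\|_{H^3}\lesssim\|g\|_\cG+\|V\|_\cH+\|\delta W\|_{H^4}.
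\]
Also $\|\delta W\|_{H^4}\lesssim\beta^{1/2}D+\beta\|\nabla W\|_{H^3}$. Absorbing small terms, we obtain
\begin{equation}\label{e:s1}
\|\nabla V\|_{\cH^2}\lesssim E:=\eps^{3/4}D+\|g\|_\cG,\qquad
\|V\|_\cH+\|\nabla W\|_{H^3}+\|\nabla z\|\lesssim D+\|g\|_\cG .
\end{equation}
It remains to estimate $D$.

\emph{Step 2: transport equations.} From now on all coefficients are evaluated at $\bar U$. The equation reads
\begin{align*}
F'V-W_y&=g^1+B^{1j}\partial_jV+O\big((\eps^2e+\delta)|V|\big),\\
G'V+W_x+\delta W&=g^2+B^{2j}\partial_jV+O\big((\eps^2e+\delta)|V|\big).
\end{align*}
Subtract $\lambda_k$ times the first line from the second and apply $l_k$. With
$T_k=\partial_x+\lambda_k\partial_y$ and $c_k^j=l_k(B^{2j}-\lambda_kB^{1j})$, we get
\begin{equation}\label{e:tr}
T_kz_k+\delta z_k=f_k+c_k^j\partial_jV+(T_kl_k)W+O\big((\eps^2e+\delta)|V|\big).
\end{equation}
Together with the first line and \eqref{e:s1}, this implies
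\begin{equation}\label{e:s2}
\sum_k\|T_kz_k\|+\Big\|V-\sum_k\partial_yz_k\,r_k\Big\|\lesssim E .
\end{equation}
Multiply \eqref{e:tr} by $az_k$, where $a$ is Lipschitz and $0\leq a\leq C$, and integrate by parts:
\begin{multline}\label{e:id}
\int\Big(\delta a-\tfrac12T_ka-\tfrac12a\,\partial_y\lambda_k\Big)z_k^2+\int a\,\partial_jz_k\,c_k^jV\\
=\int az_kf_k+\int az_k(T_kl_k)W+O\Big(\int\big(|\nabla a|+\eps^2e+\delta\big)|z_k||V|\Big).
\end{multline}

\emph{Step 3: the multipliers.} Let $\Psi(t)=\int_{-\infty}^t\rme^{-c_1|t'|/2}\rmd t'$, and define
\[
a_k=1+\sqrt\eps\sum_{m\in\{+,-\}\setminus\{k\}}\Psi(\eps\xi_m),\qquad
e^{(k)}=\sum_{m\in\{+,-\}\setminus\{k\}}e_m .
\]
For $m\neq k$ we have $T_k\xi_m\leq-\lambda_0/2$. Hence
\[
a_k=1+O(\sqrt\eps),\qquad -T_ka_k\geq c\eps^{3/2}e^{(k)},\qquad |\nabla a_k|\lesssim\eps^{3/2}e^{(k)} .
\]
From \eqref{e:dU} and genuine nonlinearity,
\[
|T_k\bar U|\lesssim\eps^2e^{(k)}+\eps^3e,\qquad
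-\partial_y\lambda_\pm\geq c\eps^2\varphi_\pm-C\eps^2e_\mp-C\eps^3e,\qquad \lambda_u=\lambda_\theta=0 .
\]
We use \eqref{e:id} with $a=a_k$ and sum over $k$. Put
\[
D_1^2=\sum_k\int\big(\delta+\eps^{3/2}e^{(k)}\big)z_k^2+\sum_\pm\int\eps^2\varphi_\pm z_\pm^2 .
\]
The first terms on the left of \eqref{e:id} add up to at least $cD_1^2-C\eps D^2$. On the right, the
Cauchy--Schwarz inequality gives
\[
\int\eps^2e^{(k)}|z_k||W|\lesssim\eps^{1/4}D_1D,\qquad \int\eps^3e|W|^2\leq\eps D^2,
\]
\[
\int\big(\eps^{3/2}e^{(k)}+\eps^2e+\delta\big)|z_k||V|\lesssim\eps^{3/4}(D_1+D)D .
\]

\emph{Step 4: the viscous terms.} Substitute $\partial_xz_k=T_kz_k-\lambda_k\partial_yz_k$, and note that
$(c_k^2-\lambda_kc_k^1)r_m=b_{km}$. By \eqref{e:s1} and \eqref{e:s2},
\[
\sum_k\int a_k\,\partial_jz_k\,c_k^jV=\sum_{k,m}b_{km}(U_0)\int\partial_yz_k\,\partial_yz_m
+O\big(\sqrt\eps D^2+E(D+E)\big).
\]
We do not need the matrix $(b_{km})$ to be definite. The Jacobian of two $H^1$ functions has integral zero, so
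\[
(\lambda_k-\lambda_m)\int\partial_yz_k\,\partial_yz_m
=\int\big(T_kz_k\,\partial_yz_m-T_mz_m\,\partial_yz_k\big)+O\big(\eps\|\partial_yz\|^2\big),
\]
with the speeds on the left evaluated at $U_0$. By \eqref{e:s2}, all terms with
$\lambda_k\neq\lambda_m$ therefore belong to the error. By \eqref{e:b}, the remaining terms are bounded
below by $c\|\partial_yz\|^2$. Combining this with Step 3, we arrive at
\begin{equation}\label{e:s4}
D_1^2+\|\partial_yz\|^2\lesssim\eps^{1/4}D^2+\|g\|_\cG\big(D+\|g\|_\cG\big)+\mathcal I .
\end{equation}

\emph{Step 5: conclusion.} The elementary inequality
$\int_\R\rme^{-c_1|t|/2}z^2\,\rmd t\lesssim\int_\R\varphi z^2\,\rmd t+\int_\R z_t^2\,\rmd t$, used with
$t=\eps\xi_\pm$ on each vertical line, gives
\[
\int\eps^2e_\pm z_\pm^2\lesssim\int\eps^2\varphi_\pm z_\pm^2+\|\partial_yz_\pm\|^2 .
\]
With \eqref{e:s2}, it follows that $D^2\lesssim D_1^2+\|\partial_yz\|^2+E^2$. Now \eqref{e:s4} and
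\eqref{e:s1} imply \eqref{e:en}. For the constant state $U_0$ the same proof applies, with $a_k=1$ and
$e_\pm=\varphi_\pm=0$.
\end{proof}

\begin{Proposition}[Estimate of the potential]\label{p:Z}
If, in addition, $W$ is symmetric, then, uniformly in $\beta'$,
\[
\|V\|_\cH+\|\nabla W\|_{H^3}+\|z\|_Z\lesssim\|g\|_\cG+\|g\|_* .
\]
\end{Proposition}
\begin{proof}
Put $\mathcal B=\|g\|_\cG^2+\mathcal I$. Let $a$ satisfy $0\leq a\leq C$, $|\nabla a|\leq C$, and
$-T_ka\geq c|\nabla a|$. By \eqref{e:en} and \eqref{e:s1}, every term in \eqref{e:id} that contains no
derivative of $a$ is $O(\mathcal B)$. Young's inequality, applied to $\int|\nabla a||z_k||V|$, then gives
\[
\int|\nabla a|\,z_k^2\lesssim\mathcal B .
\]
First let $a=a(x)$ decrease linearly from $1$ to $0$ on $[x_0,x_0+1]$. This is admissible for every $k$,
and bounds $\int z^2$ on each vertical strip of unit width by $C\mathcal B$. With the bound on $\nabla W$,
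Sobolev embedding yields $\|z\|_{L^\infty}^2+\|z\|_{L^\infty_xL^2_y}^2\lesssim\mathcal B$.

Next, for $k=\pm$, take $a=a(y)$ with $a'=\mp\langle y\rangle^{-1-\alpha}$. This bounds
$\int\langle y\rangle^{-1-\alpha}z_\pm^2$. By symmetry and \eqref{e:l}, $z_u$ and $z_\theta$ are odd in $y$,
so Hardy's inequality bounds $\int\langle y\rangle^{-2}(z_u^2+z_\theta^2)$ by $4\|\partial_yz\|^2$.
The weight $\eps^2e$ is already included in $D$. Altogether,
\[
\|z\|_Z^2\lesssim\mathcal B\leq\|g\|_\cG^2+\|g\|_*\|z\|_Z .
\]
Since $W\in H^4$, the norm $\|z\|_Z$ is finite, and the claim follows.
\end{proof}

\subsection{Invertibility and continuation in the weight}\label{s:43}

Let $\sL^0_\beta$ be the operator $\sL_\beta$ with $\bar U$ replaced by $U_0$. It has constant coefficients.

\begin{Lemma}\label{l:const}
The operator $\sL^0_\beta:\cH\times\cW\to\cG$ is invertible. For every $n\geq0$, square integrable solutions
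of $\sL^0_\beta(V,W)=g$ satisfy $\|V\|_{\cH^n}\lesssim\beta^{-1/2}\|g\|_{\cG^n}$.
\end{Lemma}
\begin{proof}
Here $\delta=\beta$, so $\mathcal I\lesssim\|g\|\|W\|\leq\beta^{-1/2}\|g\|D$. By \eqref{e:en},
\[
\|V\|_\cH+\beta^{1/2}\|W\|+\|\nabla W\|_{H^3}\lesssim\beta^{-1/2}\|g\|_\cG .
\]
The equation $\partial_xW_1+\beta W_1=V_2+g^2_1$ controls the rest of the norm in $\cW$. Thus
$\sL^0_\beta$ is bounded below. After conjugation with the Fourier weights that define the norms, it is
multiplication on $L^2$ by a continuous $8\times8$ matrix function. This square matrix is then uniformly
bounded below, and hence uniformly invertible. The estimate for general $n$ follows because $\sL^0_\beta$
commutes with powers of $1-\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lin}]
The difference $\sL_\beta-\sL^0_\beta$ acts only on $V$ and has norm $O(\eps)$. Since
$\eps\beta^{-1/2}=\eps^{1/4}$, Lemma \ref{l:const} and a Neumann series show that $\sL_\beta$ is invertible.
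For $0<\beta'\leq\beta$ we have $\mathcal I\lesssim(\beta')^{-1/2}\|g\|D$. As in the previous proof,
$\sL_{\beta'}$ is therefore bounded below, locally uniformly in $\beta'$. By the method of continuity it
is invertible for all $\beta'\in(0,\beta]$.

Let $g$ be symmetric with $\|g\|_\cY<\infty$, and set
\[
(V,W)=\varrho_{\beta'}^{-1}\sL_{\beta'}^{-1}(\varrho_{\beta'}g).
\]
Then $\sL(V,W)=g$. The weighted spaces increase with $\beta'$, so by uniqueness $(V,W)$ does not depend on
$\beta'$. Also by uniqueness, it is symmetric. The quotient $\varrho_{\beta'}/\varrho$ and its derivatives
are bounded uniformly in $\beta'$. Proposition \ref{p:Z} thus gives
\[
\|\varrho_{\beta'}V\|_\cH+\|\varrho_{\beta'}\partial_yW\|_{H^3}+\|\varrho_{\beta'}W\|_{L^\infty_xL^2_y}
\lesssim\|g\|_\cY .
\]
We let $\beta'\to0$ and apply Fatou's lemma.
\end{proof}

\section{Applications and discussion}\label{s:5}

We first evaluate the energy component of the selection rule \eqref{e:sel}, which completes the proof of
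Theorem \ref{t:1}. We then comment on consequences and limitations.

\subsection{The enthalpy flux of the wake}\label{s:51}

The total enthalpy has the same value $H_0$ in the states $U_0,U_1,U_2$. For a planar layer $S$, let
$I(S)=\int_\R(P_4(S)-H_0)\,\rmd y$. The fourth component of \eqref{e:sel} reads
\begin{equation}\label{e:en4}
u_2m_u+c_pm_\theta=2\big(I(S_\rmi)-I(S_\rmr)\big).
\end{equation}
In physical coordinates, $I(S)$ is the flux of $\rho(H-H_0)\bu-\mathbb S\bu-\kappa\nabla\theta$ through a
vertical line. Let $n$ be the coordinate normal to the layer, increasing along the flow. Let $u_n>0$ be the
normal velocity and $u_t>0$ the tangential velocity, which is constant. The normal component of this field
vanishes identically,
\begin{equation}\label{e:norm}
\rho u_n(H-H_0)=(2\mu+\mu')u_n\partial_nu_n+\kappa\,\partial_n\theta .
\end{equation}
Its tangential component is $\rho(H-H_0)u_t-\mu'u_t\partial_nu_n$. Therefore
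\[
I(S)=u_t\int_\R\Big(2\mu\,\partial_nu_n+\frac{\kappa\,\partial_n\theta}{u_n}\Big)\rmd n .
\]
We substitute $c_p\partial_n\theta=\partial_nH-u_n\partial_nu_n$. By \eqref{e:norm} and Lemma \ref{l:prof},
$H-H_0=O(\eps^2)$. An integration by parts then shows that $\partial_nH$ contributes $O(\eps^3)$, so that
\begin{equation}\label{e:I}
I(S)=u_t\int\Big(2\mu-\frac{\kappa}{c_p}\Big)\rmd u_n+O(\eps^3).
\end{equation}
The product of $u_t$ with the drop of $u_n$ across the layer is the modulus of the cross product of the two
end velocities. It equals $u_0|v_1|$ for the incident shock and $u_2|v_1|$ for the reflected one. The jump
conditions give
\[
|v_1|=\frac{\sqrt{M^2-1}}{\rho_0u_0}\,\eps+O(\eps^2),\qquad u_0-u_2=\frac{2\eps}{\rho_0u_0}+O(\eps^2).
\]
If $\mu$ and $\kappa$ are constant, \eqref{e:en4} and \eqref{e:I} yield
$u_2m_u+c_pm_\theta=-2(2\mu-\kappa/c_p)|v_1|(u_0-u_2)+O(\eps^3)$, which is \eqref{e:flux}.

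For variable coefficients there is one more term. Let $\varpi=2\mu-\kappa/c_p$, and let $\varpi_p$ be its
derivative with respect to pressure at constant entropy, at $U_0$. Inside the layers the entropy varies by
$O(\eps^2)$, and $u_n$ is an affine function of $p$ up to $O(\eps^2)$. The mean value of $\varpi$ in
\eqref{e:I} is therefore $\varpi(U_0)+\frac12\eps\varpi_p+O(\eps^2)$ for the incident layer, and
$\varpi(U_0)+\frac32\eps\varpi_p+O(\eps^2)$ for the reflected one. We obtain
\begin{equation}\label{e:fluxvar}
u_2m_u+c_pm_\theta=-\big(4\varpi(U_0)-2\rho_0u_0^2\,\varpi_p\big)\frac{\sqrt{M^2-1}}{(\rho_0u_0)^2}\,\eps^2+O(\eps^3).
\end{equation}
Thus \eqref{e:flux} in Theorem \ref{t:1}, and the Prandtl number criterion stated after it, are asserted for
$\varpi_p=0$, in particular for constant $\mu$ and $\kappa$. In general \eqref{e:fluxvar} takes the place of
\eqref{e:flux}. All other statements of the paper hold for variable coefficients as they stand.

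\subsection{Summary and open questions}\label{s:52}

We have shown that the regular reflection of a weak shock has a viscous structure, and that conservation
laws fix the shift of the reflected layer and the strength of the wake. Two consequences are immediate.
If $U$ is the solution of Theorem \ref{t:1}, then $U(x_1/\ell,x_2/\ell)$ solves \eqref{e:ns}--\eqref{e:wall}
with all transport coefficients multiplied by $\ell$. By Definition \ref{d:1}, it converges to the inviscid
reflection as $\ell\to0$, locally uniformly away from the two shocks. Also, \eqref{e:wall} is invariant under
Galilean transformations along the wall. In the frame of the upstream gas, our solution is a traveling wave
that describes a weak shock running obliquely along a wall into gas at rest.

The threshold $\eps_0$ depends on $M$, and the proof needs all three states to be supersonic. It says nothing
about strong shocks, or about reflections near the sonic and detachment angles. For crossing shocks of unequal
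strength one expects a slip line in place of the wake. Its displacement effect decays more slowly than the one
in Section \ref{s:3}, so a longer farfield expansion would be required. Mach reflection, and the stability of
the present solutions under the time-dependent equations, are not addressed here.

\end{document}
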